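# Localization for the quantum kicked rotor beyond the perturbative regime

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Identify $L^2(\mathbb R/2\pi\mathbb Z,\,d\theta/2\pi)$ with $\ell^2(\mathbb Z)$ through the basis $\delta_n=e^{in\theta}$. Write $\hat n=-i\partial_\theta$ and $e(s)=e^{2\pi is}$. Let $V$ be a real-valued, real-analytic, $2\pi$-periodic function. The quantum kicked rotor has Floquet operator
$$e^{-i\hbar(\hat n+\beta)^2/2}\,e^{-iV(\theta)}.$$
The standard kick is $V=\kappa\cos\theta$. The number $\beta$ is the quasi-momentum, and $\beta=0$ is the original rotor. Up to a scalar, this operator is
$$U=U_{\alpha,x}=e(\alpha\hat n^2+x\hat n)\,e^{-iV},\qquad \alpha=-\hbar/4\pi,\quad x=2\alpha\beta .$$

Call $U$ **localized** if it has an orthonormal basis of exponentially decaying eigenvectors and $\sup_{t\in\mathbb Z}\|\hat n^sU^t\psi\|<\infty$ for all smooth $\psi$ and all $s\in\mathbb N$. Localization for typical $\hbar$ has been conjectured since the numerical work of Casati, Chirikov, Izrailev and Ford [3] and its heuristic explanation by Fishman, Grempel and Prange [5].

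### Previous results

Some arithmetic condition is needed. Rational $\alpha$ produces quantum resonances (Izrailev–Shepelyansky), and Liouville $\alpha$ can produce continuous spectrum (Casati–Guarneri [4]).

The best localization theorem I know is Bourgain's [1], [2, Ch. 16]. It requires $\kappa$ to be sufficiently small, and it removes a set of parameters of small measure. It does not apply to any specified $\alpha$.

The later results I know for long-range skew-shift operators are also perturbative. These include Shi–Yuan on the associated tangent model and Liu–Powell–Wang on transport bounds. The non-perturbative results of Krüger and of Cedzich–Werner concern five-diagonal CMV matrices and do not cover the rotor. This account is from memory.

### New results

Call $\alpha$ **Diophantine** if $\operatorname{dist}(k\alpha,\mathbb Z)\ge c_0k^{-b}$ for all $k\ge1$, for some $c_0>0$ and $b\ge1$. Define
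$$\mathcal E(t)=\int_0^1\|\hat nU_{\alpha,x}^t\delta_0\|^2dx,\qquad 
\Omega_V=\{\alpha:\ \mathcal E(t)<4t^2\text{ for some integer }t\ge1\}.$$

**Theorem 1.** Let $V$ be an analytic kick of any size.

**(a)** For every Diophantine $\alpha\in\Omega_V$, the operator $U_{\alpha,x}$ is localized for almost every $x$. Moreover, $\int_0^1\sup_t\|\hat n^sU_{\alpha,x}^t\psi\|^2dx<\infty$ for all smooth $\psi$ and all $s$.

**(b)** For these $\alpha$ and for every $x$, we have $\|\hat n^sU_{\alpha,x}^t\psi\|\le C_{s,\psi}(\log(2+|t|))^{24bs}$.

**(c)** For every $\beta$, including $\beta=0$, the operator $U_{\alpha,2\alpha\beta}$ is localized for almost every $\alpha\in\Omega_V$.

**Theorem 2.** The set $\Omega_V$ is open, and:

**(i)** If $\int|V'|^2\,d\theta/2\pi<8$, then $\Omega_V=\mathbb R$.

**(ii)** For every $V$, the set $\Omega_V$ contains a punctured neighbourhood of $0$.

**(iii)** If $V=\kappa\cos\theta$ and $\kappa$ lies outside a countable set, then $\Omega_V$ is dense.

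For the standard rotor this has three consequences.

1. **The conjecture holds for $|\kappa|<4$.** Localization holds for every $\beta$ and almost every $\hbar$. It also holds for every Diophantine $\alpha$, such as the golden mean, and almost every $\beta$. The classical chaos parameter $\kappa\hbar$ is unrestricted.
2. **Localization occurs for arbitrarily strong kicks.** For all but countably many $\kappa$, the same statements hold within an open dense set of $\hbar$.
3. **Diffusion is impossible at every kick strength.** For Diophantine $\alpha$, either $\mathcal E$ is bounded or $\mathcal E(t)\ge4t^2$ for all $t\geq1$.

I do not prove that $\Omega_V$ has full measure for large $\kappa$. That part of the conjecture is reduced here to excluding ballistic motion.

### Method and credit

The key idea of Krüger's paper [6], adapted there from Bourgain–Goldstein, is that $x$ is a *fast variable* of the skew-shift. Resonances near the origin lie on curves $y=\xi(x)$ of controlled slope. Translation by $n$ adds $n$ to the slope, so double resonances can be removed with $\alpha$ fixed.

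Krüger follows one such curve to produce one eigenvalue of a Schrödinger operator. For the rotor, the coordinate $y$ is the quasi-energy itself, so the idea can be applied to the whole spectrum at once (§4).

The second ingredient is a determinant estimate that replaces perturbative multiscale analysis (§3). It uses Cramer's rule in the manner of Jitomirskaya and Bourgain–Jitomirskaya, Combes–Thomas conjugation, and subharmonicity in the spirit of Herman. The condition defining $\Omega_V$ resembles the break-time heuristic of Chirikov, Izrailev and Shepelyansky.

## 2. Finite boxes

In §§2–3, $\alpha$ is Diophantine and $a=1/(24b)$. Constants may depend on $V$ and $\alpha$. **All estimates there are uniform in $x$ and in the position of the box.**

Direct computation gives
$$U_{\alpha,x}(j+n,k+n)=e(\alpha n^2+xn)\,U_{\alpha,x+2n\alpha}(j,k).\tag{1}$$
With $W=-V'$, it also gives
$$U^{-t}\hat nU^t-\hat n=\sum_{s=0}^{t-1}U^{-s}WU^s.\tag{2}$$

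Fix $\rho\in(0,1)$ with $\sum_j|\hat V(j)|e^{2\rho|j|}<\infty$. A *cut* is a half-integer. For a finite set $\mathcal C$ of cuts, let $V^{\mathcal C}$ be the matrix of $V$ with all entries that cross a cut set to zero. Put
$$U^{\mathcal C}=e(\alpha\hat n^2+x\hat n)e^{-iV^{\mathcal C}}.$$
Cutting at both ends of an interval $\Lambda$ produces a unitary block $U_\Lambda$ on $\ell^2(\Lambda)$.

The exponential series gives, for $0\le s\le1$,
$$|e^{-isV^{\mathcal C}}(j,k)|\le h(j-k),\qquad h=\sum_{p\ge0}\frac{|\hat V|^{*p}}{p!},\qquad\sum_j h(j)e^{2\rho|j|}<\infty .$$
If $(j,k)$ crosses a cut $\ell$, then $|j-k|=|j-\ell|+|k-\ell|$. Duhamel's formula therefore gives
$$|(U^{\mathcal C}-U^{\mathcal C\cup\{\ell\}})(j,k)|\le Ce^{-2\rho(|j-\ell|+|k-\ell|)}.\tag{3}$$

Let $g$ be real with $|g|\le\rho$. By Schur's test, $e^{g\hat n}U^{\mathcal C}e^{-g\hat n}$ and $[\hat n,U^{\mathcal C}]$ are uniformly bounded. By (3), adding a cut changes each of them by $O(1)$ in trace norm. Schur's test also gives, in operator norm,
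$$A_g:=e^{g\hat n}U_\Lambda e^{-g\hat n}=U_\Lambda+g[\hat n,U_\Lambda]+O(g^2).\tag{4}$$

Put $J_t=U_\Lambda^{-t}\hat nU_\Lambda^t-\hat n$. This matrix is self-adjoint, has trace zero, and satisfies $\|J_t\|\le Ct$.

**Lemma 3.** Let $N=|\Lambda|\to\infty$.

(a) For all $k\ge1$, $|\operatorname{tr}U_\Lambda^k|\le Ck^3N^{1-8a}$.

(b) Fix $g$ and a word in $A_g,A_g^*$ in which the two letters occur different numbers of times. Its trace is $o(N)$.

(c) For fixed $t$, $\operatorname{tr}J_t^2=N\mathcal E(t)+o(N)$.

*Proof.* Replace each trace by the sum over $\Lambda$ of the diagonal entries of the corresponding uncut operator. By the trace norm bounds, the error is $O(k)$ in (a) and $O(1)$ in (b) and (c). By (1), the new sum has the form
$$\sum_{n\in\Lambda}e\big(k(\alpha n^2+xn)\big)\,\phi(x+2n\alpha),\tag{5}$$
where $\phi(x)$ is the $(0,0)$ entry, a continuous $1$-periodic function. In (b), $k\neq0$ is the difference of the letter counts.

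In (c), $k=0$ and $\phi(x)=\|\hat nU^t\delta_0\|^2$. Unique ergodicity of the rotation by $2\alpha$ proves (c).

For $k\ne0$, Dirichlet's theorem gives a reduced fraction $u/v$ with $v\le N$ and $|k\alpha-u/v|\le1/(vN)$. The Diophantine condition forces $v\ge(c_0N)^{1/b}/|k|$. Weyl's inequality, with $\epsilon=1/(6b)$, yields
$$\sup_y\Big|\sum_{n\in\Lambda}e(k\alpha n^2+yn)\Big|\le CN^{1+\epsilon}\Big(\frac1v+\frac1N+\frac v{N^2}\Big)^{1/2}\le C|k|^{1/2}N^{1-8a}.$$
Approximating $\phi$ uniformly by trigonometric polynomials proves (b).

In (a), telescoping and (2) show that $\phi$ has Lipschitz constant at most $2\pi\sum_{s=1}^k\|\hat nU^s\delta_0\|\le Ck^2$. Hence $\sum_j|\hat\phi(j)|\le Ck^2$. Expanding $\phi$ in (5) proves (a). ∎

**Lemma 4.** For $|w|<1$,
$$\big|\log|\det(1-wU_\Lambda)|\big|\le CN^{1-2a}\log\frac2{1-|w|}.$$

*Proof.* By the Erdős–Turán inequality, the discrepancy of the eigenvalues on the circle is at most
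$$C\Big(\frac1H+\sum_{k\le H}\frac{|\operatorname{tr}U_\Lambda^k|}{kN}\Big).$$
For $H=\lceil N^{2a}\rceil$ this is $O(N^{-2a})$. Koksma's inequality bounds the error of an empirical mean by the discrepancy times the total variation. Apply it to $\xi\mapsto\log|1-we(\xi)|$, which has mean zero and variation $2\log\frac{1+|w|}{1-|w|}$. ∎

## 3. A propagation bound for every $x$

Assume now that $\alpha\in\Omega_V$. Fix $t_0$ and $\sigma$ with
$$\sigma_0:=\frac{\sqrt{\mathcal E(t_0)}}{2t_0}<\sigma<1.$$
Below, $d\zeta$ is normalized Haar measure on the unit circle.

**Lemma 5.** If $X,Y$ are $d\times d$ matrices of norm at most $r$, then
$$\int\log|\det(X-\zeta Y)|\,d\zeta\le d\log r.$$

*Proof.* Scale to $r=1$. In singular value decompositions of $X$ and $Y$, replace the singular values by $2d$ complex variables. The integral is plurisubharmonic in these variables, so its maximum on the closed unit polydisc is attained where all of them have modulus one. There $X$ and $Y$ are unitary. The integral then vanishes, because $\int\log|1-\zeta\lambda|\,d\zeta=0$ for $|\lambda|=1$. ∎

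**Lemma 6.** There is $g_0>0$ such that, for large $N$, all $|w|\le1$ and all $j,k\in\Lambda$,
$$|\operatorname{adj}(1-wU_\Lambda)(j,k)|\le e^{g_0(\sigma N-|j-k|)}.$$

*Proof.* For $0<|g|\le\rho$, put
$$B(w)=1-wA_g,\qquad F(w)=\tfrac12\log\det\big(B(w)^*B(w)+g^4\big).$$
The norm of an adjugate is the product of the $N-1$ largest singular values. Therefore
$$e^{g(j-k)}|\operatorname{adj}(1-wU_\Lambda)(j,k)|\le\|\operatorname{adj}B(w)\|\le g^{-2}e^{F(w)}.\tag{6}$$

*Step 1: the circular mean of $F$.* Constants in this step are independent of $g$ and $N$.

Let $Z=t_0^{-1}\sum_{s=0}^{t_0-1}J_s$. Since $U_\Lambda^{-1}J_sU_\Lambda=J_{s+1}-J_1$,
$$J_1+U_\Lambda^{-1}ZU_\Lambda-Z=J_{t_0}/t_0.$$
Put $H=gJ_{t_0}/t_0$. Then (4) gives
$$e^{gZ}A_ge^{-gZ}=U_\Lambda(1+H)+O(g^2).$$

Split $H=H_+-H_-$ into its positive and negative parts. Set $L=e^{gZ}$ and $R=e^{-gZ}e^{-H_+}$. The matrices
$$X:=LR=e^{-H_+},\qquad Y:=wLA_gR=wU_\Lambda e^{-H_-}+O(g^2)$$
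have norm at most $1+Cg^2$. For $|\zeta|=1$ and $B=B(\zeta w)$,
$$\begin{pmatrix}L&0\\0&R^*\end{pmatrix}
\begin{pmatrix}B&-g^2\zeta\\ g^2&\zeta B^*\end{pmatrix}
\begin{pmatrix}R&0\\0&L^*\end{pmatrix}
=\begin{pmatrix}X&0\\ g^2R^*R&-Y^*\end{pmatrix}
-\zeta\begin{pmatrix}Y&g^2LL^*\\0&-X^*\end{pmatrix}.$$
The determinant of the left side has modulus $\exp(2F(\zeta w)-2\operatorname{tr}H_+)$. Both matrices on the right have norm at most $1+Cg^2$. Lemma 5 gives
$$\int F(\zeta w)\,d\zeta\le\operatorname{tr}H_++CNg^2.$$

Since $\operatorname{tr}H=0$, Lemma 3(c) gives
$$\operatorname{tr}H_+=\tfrac12\operatorname{tr}|H|\le\tfrac12(N\operatorname{tr}H^2)^{1/2}=N|g|(\sigma_0+o(1)).$$
Fix $g_0\in(0,\rho]$ with $\sigma_0+Cg_0<\sigma$, and take $g=\pm g_0$.

*Step 2: removing the mean.* Given $\epsilon>0$, choose a polynomial $P$ within $\epsilon$ of $\frac12\log(s+g^4)$ on a fixed interval $[0,C]$ containing the spectra of all the matrices $B^*B$. Then $|F-\operatorname{tr}P(B^*B)|\le\epsilon N$.

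Expand $\operatorname{tr}P(B^*B)$ into words in $wA_g$ and $\bar wA_g^*$. Circular averaging preserves the words with equal letter counts and removes the others. The removed words have trace $o(N)$ by Lemma 3(b). As $\epsilon$ is arbitrary,
$$F(w)=\int F(\zeta w)\,d\zeta+o(N)$$
uniformly for $|w|\le1$.

Insert both steps into (6), choosing the sign of $g$ to be that of $j-k$. ∎

**Proposition 7.** There are $C,\gamma>0$ such that, for every $x$,
$$|U^t(m,n)|\le Ce^{-\gamma|m-n|}\qquad\text{whenever }|t|\le\exp(|m-n|^a).$$

*Proof.* We may assume that $|m-n|$ is large. Let $\Lambda$ consist of the $N=|m-n|-1$ sites strictly between $m$ and $n$. Let $\ell_1$ and $\ell_2$ be its boundary cuts next to $m$ and $n$ respectively. Put $T=\exp(|m-n|^a)=e^{o(N)}$, and let $|w|=1-1/T$.

Write $U_0=U$, $U_1=U^{\{\ell_1\}}$ and $U_2=U^{\{\ell_1,\ell_2\}}$. Put $G_i=(1-wU_i)^{-1}$ and $\Gamma_i=U_{i-1}-U_i$. Then $\|G_i\|\le T$ and $G_1(m,n)=0$. Two resolvent identities give
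$$G_0(m,n)=w\,(G_0\Gamma_1G_2)(m,n)+w^2(G_0\Gamma_1G_2\Gamma_2G_1)(m,n).\tag{7}$$
The vector $G_2\delta_n$ is supported beyond $\ell_2$. By (3), the first term is $O(T^2e^{-\rho N})$.

Let $\epsilon=(1-\sigma)/4$, and let $I_i$ be the set of sites within $\epsilon N$ of $\ell_i$. By (3),
$$\|\Gamma_1G_2\Gamma_2\|\le CTe^{-\rho\epsilon N}+C\|1_{I_1}G_21_{I_2}\|.$$
For $j\in I_1$ and $k\in I_2$, the entry $G_2(j,k)$ vanishes unless both sites lie in $\Lambda$. In that case $|j-k|\ge(1-2\epsilon)N$, so Cramer's rule with Lemmas 4 and 6 gives
$$|G_2(j,k)|\le\exp(-2\epsilon g_0N+CN^{1-a}).$$
Thus (7) is $O(e^{-\gamma N})$ for some $\gamma>0$.

Finally, $U^t(m,n)$ is the $t$-th Taylor coefficient of $G_0(m,n)$ in $w$. Cauchy's estimate proves the claim for $0\le t\le T$, since $(1-1/T)^{-T}\le4$. Negative times follow by taking adjoints. ∎

Proposition 7 implies
$$\|\hat n^sU^t\delta_m\|\le C_s\big(|m|+\log^{1/a}(2+|t|)\big)^s.$$
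Summing against the Fourier coefficients of $\psi$ proves **Theorem 1(b)**.

## 4. The fast variable

Write $\Lambda_n=n+[-N,N]$, and let $\Sigma_n$ be the spectrum of $U_{\Lambda_n}$. We first show that the spectral measure of $\delta_n$ is concentrated near $\Sigma_n$.

**Lemma 8.** Let $\alpha\in\Omega_V$ be Diophantine and let $r>0$. Put
$$S_n=\{z:|z|=1,\ \operatorname{dist}(z,\Sigma_n)\ge N^{-r}\}.$$
Then $\|1_{S_n}(U)\delta_n\|\le C_re^{-cN}$ for all $x$ and $n$, with $c>0$.

*Proof.* Let $T=\lfloor\exp((N/2)^a)\rfloor$. For $0\le s\le T$, Proposition 7 shows that the part of $U^s\delta_n$ at distance at least $N/2$ from $n$ is exponentially small in $N$. Telescoping and (3) then give
$$\|U^t\delta_n-U_{\Lambda_n}^t\delta_n\|\le Ce^{-cN}\qquad(0\le t\le T).$$

For $z\in S_n$, let $P_z(\lambda)=((1+\bar z\lambda)/2)^T$. The moduli of its coefficients sum to one, and on the unit circle $|P_z(\lambda)|^2=(1-|\lambda-z|^2/4)^T$. Hence
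$$\|P_z(U)\delta_n\|\le e^{-TN^{-2r}/8}+Ce^{-cN}\le C_re^{-cN}.$$
On the arc $|\lambda-z|\le1/T$ we have $|P_z|^2\ge1/2$. This arc therefore has exponentially small spectral measure. Cover $S_n$ by $O(T)=e^{o(N)}$ such arcs. ∎

The next lemma is the form that Krüger's idea takes for the rotor. Consider two one-parameter families:

- **(A)** $\alpha$ is fixed and the parameter is $u=x$.
- **(B)** $\beta$ is fixed, the parameter is $u=\alpha$, and $x=2\alpha\beta$.

**Lemma 9.** Let $|n|$ be large, $|n|\ge24|m|$, $N=\lfloor|n|/4\rfloor$ and $0<\eta<1/2$. In either family, the set of $u$ in a given unit interval for which $\operatorname{dist}(\Sigma_m,\Sigma_n)<2\eta$ has measure at most $16(2N+1)^2\eta$.

*Proof.* In (B), multiply both blocks by $e(\alpha\beta^2)$. This does not change the distance between their spectra. Then
$$\partial_uU_\Lambda=2\pi i\,p(\hat n)U_\Lambda,$$
with $p(j)=j$ in (A) and $p(j)=(j+\beta)^2$ in (B).

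By Rellich's theorem, an analytic one-parameter family of unitary matrices has analytic eigenvalues $e(\xi(u))$ and analytic unit eigenvectors $\varphi(u)$. Differentiation gives $\xi'=\langle\varphi,p(\hat n)\varphi\rangle$. So $\xi'$ lies in the convex hull of $p(\Lambda)$.

Take one eigenphase $\xi$ of the block on $\Lambda_m$ and one eigenphase $\tilde\xi$ of the block on $\Lambda_n$. In (A), $|\tilde\xi'-\xi'|$ lies in $[|n|/3,\,5|n|/3]$. In (B), once $|n|\ge24|\beta|$, it lies in $[n^2/3,\,16n^2/9]$.

In both cases $\tilde\xi-\xi$ is monotone, with speed in $[\mu,6\mu]$ for some $\mu\ge1$. It is therefore within $\eta$ of an integer on a set of measure at most $(6\mu+2)\cdot2\eta/\mu\le16\eta$. Sum over the pairs of eigenphases. ∎

**Proof of Theorem 1(a) and (c).** Define
$$Q(m,n)=\sup\{|\langle\delta_n,f(U)\delta_m\rangle|:\ f\text{ Borel},\ |f|\le1\}.$$
For $|n|\ge24|m|$ with $|n|$ large, and $N=\lfloor|n|/4\rfloor$, call $(m,n)$ *resonant* if $\operatorname{dist}(\Sigma_m,\Sigma_n)<2N^{-r}$.

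For a non-resonant pair, $S_m\cup S_n$ is the whole circle. If $\alpha\in\Omega_V$ is Diophantine, Lemma 8 then gives
$$Q(m,n)\le\|1_{S_m}(U)\delta_m\|+\|1_{S_n}(U)\delta_n\|\le C_re^{-c|n|}.\tag{8}$$

Take $r=5$. By Lemma 9, a given pair is resonant on a parameter set of measure $O(|n|^{-3})$. There are $O(|n|)$ values of $m$ for each $n$. By Borel–Cantelli, almost every parameter has only finitely many resonant pairs. Also, almost every $\alpha$ is Diophantine. So for almost every parameter in (a) or (c),
$$Q(m,n)\le Ce^{-c|n|}\qquad\text{for all }|n|\ge24|m|,\tag{9}$$
with constants depending on the parameter.

By (9), each orbit $\{U^t\delta_m\}$ is precompact. By the RAGE theorem, each $\delta_m$ lies in the pure point subspace. For an eigenprojection $\Pi$, the vectors $\Pi\delta_m$ span a dense subspace of its range and decay exponentially by (9). Gram–Schmidt gives the required eigenbasis.

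Since $Q\le1$,
$$\sup_t\|\hat n^sU^t\delta_m\|^2\le(24|m|)^{2s}+\sum_{|n|\ge24|m|}n^{2s}Q(m,n).\tag{10}$$
By (9), this is $O((1+|m|)^{2s})$. Summing over the Fourier coefficients of a smooth $\psi$ proves localization.

In family (A), (8) and Lemma 9 also give $\int_0^1Q(m,n)\,dx\le C_r(1+|n|)^{2-r}$ for every $r$ and all $|n|\ge24|m|$. Integrate (10) with $r=2s+4$ and apply Minkowski's inequality. This proves the averaged bound in (a). ∎

## 5. Proof of Theorem 2

Put $K=e^{-iV}$. By (2),
$$\mathcal E(t)=\int_0^1\Big\|\sum_{s=0}^{t-1}U^{-s}WU^s\delta_0\Big\|^2dx.$$
Strong continuity and dominated convergence show that $\mathcal E(t)$ is continuous in $\alpha$. Hence $\Omega_V$ is open.

### 5.1. Part (i)

Let $D=e(\alpha\hat n^2+x\hat n)$. Averaging $D^*BD$ over $x$ extracts the diagonal of $B$. The diagonal of $W$ is zero, and that of $W^2$ is the constant $\|V'\|_{L^2}^2$. Therefore
$$\mathcal E(2)=\int_0^1\|KW\delta_0+D^*WDK\delta_0\|^2dx=2\|V'\|_{L^2}^2.$$
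This is less than $16$ under the hypothesis of (i). For $V=\kappa\cos\theta$ it equals $\kappa^2$. ∎

### 5.2. Neighbourhoods of rationals

Let $q$ be odd and $\gcd(p,q)=1$. Expand
$$e(pn^2/q)=\sum_{l\bmod q}c_l\,e(ln/q).$$
The $q\times q$ circulant matrix $\Theta_{jk}=c_{k-j}$ has eigenvalues $e(pn^2/q)$, so it is unitary. Define
$$M(\theta)=\Theta e^{-i\mathbf V(\theta)},\qquad\mathbf V(\theta)=\operatorname{diag}\big(V(\theta+2\pi j/q)\big)_{j\bmod q}.$$

**Proposition 10.** If $M(\theta)$ has simple spectrum for every real $\theta$, then $\Omega_V$ contains a punctured neighbourhood of $p/q$.

The case $q=1$, $p=0$ is part (ii).

*Proof. Step 1: at $\alpha=p/q$, transport is slow for small $x\ne0$.* Put
$$v(x)=\limsup_{t\to\infty}\frac1t\Big\|\sum_{s=0}^{t-1}U_{p/q,x}^{-s}WU_{p/q,x}^s\Big\|.$$
By (1), $v$ has periods $1$ and $2p/q$, hence period $1/q$. We claim that
$$v(x)\le C|x|\qquad\text{for }x\ne0.\tag{11}$$

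Consider the isometry $\psi\mapsto q^{-1/2}(\psi(\theta+2\pi j/q))_j$ into $\mathbb C^q$-valued functions. It intertwines $U_{p/q,x}$ with multiplication by $M$ followed by translation by $2\pi x$. It intertwines $W$ with $\widetilde W=-\mathbf V'=-iM^{-1}M'$. Conjugation by the evolution acts on matrix functions as the sup-norm isometry
$$(\Psi B)(\theta)=M(\theta)^{-1}B(\theta-2\pi x)M(\theta).$$

Enumerate all real eigenphases of $M(\theta)$ increasingly as smooth functions $E_j(\theta)$, $j\in\mathbb Z$, with $E_{j+q}=E_j+2\pi$. Periodicity of $M$ gives $E_j(\theta+2\pi)=E_{j+k}(\theta)$ for some fixed $k$. So $\sum_{j=1}^qE_j$ increases by $2\pi k$ over one period. This sum equals a constant minus $\operatorname{tr}\mathbf V$, which is periodic. Hence $k=0$.

Let $P_j$ be the eigenprojections. Then $H=\sum_{j=1}^qE_jP_j$ is smooth and periodic, and it commutes with $M$. First-order perturbation theory gives
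$$P_j\widetilde WP_j=E_j'P_j=P_jH'P_j.$$
So $R=\widetilde W-M^{-1}H'M$ satisfies $P_jRP_j=0$. It follows that $R=M^{-1}BM-B$ for the smooth periodic function
$$B=\sum_{1\le j\ne k\le q}\frac{P_jRP_k}{e^{i(E_k-E_j)}-1}.$$
Taylor's formula now gives
$$\widetilde W=(\Psi-1)\Big(B-\frac H{2\pi x}\Big)+O(|x|).$$
The first term telescopes in $\sum_{s<t}\Psi^s\widetilde W$. This proves (11).

*Step 2: the slow values of $x$ control nearby $\alpha$.* For any $\alpha$, consider bounded, strongly continuous, $1$-periodic operator families $B_x$ satisfying
$$B_x(j+1,k+1)=B_{x+2\alpha}(j,k).$$
Put $\|B\|_2^2=\int_0^1\|B_x\delta_0\|^2dx$ and $\Phi B=U^{-1}BU$. By (1), $\Phi$ preserves this class.

A change of variables shows that $\|B^*\|_2=\|B\|_2$. This remains true if the covariance relation holds only up to a phase, as it does for $BU$. Hence
$$\|\Phi B\|_2=\|BU\|_2=\|U^{-1}B^*\|_2=\|B\|_2.$$
By subadditivity,
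$$\nu_\alpha(B):=\lim_{t\to\infty}\frac1t\Big\|\sum_{s<t}\Phi^sB\Big\|_2=\inf_{t\geq 1}\frac1t\Big\|\sum_{s<t}\Phi^sB\Big\|_2.$$
This is a seminorm bounded by $\|\cdot\|_2$, and it vanishes on every $\Phi B-B$. Moreover, $\alpha\in\Omega_V$ exactly when $\nu_\alpha(W)<2$.

Fix a small $\eta>0$. Choose a smooth $1/q$-periodic function $\chi$ of mean one, supported in $(0,\eta)+q^{-1}\mathbb Z$, with $0\le\chi\le2/(q\eta)$. Write $\chi=1+f'$ with $f$ also $1/q$-periodic.

Let $2\alpha=2p/q+\epsilon$ with $\epsilon\ne0$. The family
$$F_x=\epsilon^{-1}f(x+2\alpha\hat n)=\epsilon^{-1}f(x+\epsilon\hat n)$$
belongs to our class. Taylor's formula and Schur's test give
$$[F_x,K]=[\hat n,K]f'(x+\epsilon\hat n)+O_\chi(|\epsilon|)$$
in operator norm. Since $\Phi F-F=K^{-1}[F,K]$ and $K^{-1}[\hat n,K]=W$,
$$W+\Phi F-F=W\chi(x+\epsilon\hat n)+O_\chi(|\epsilon|).$$
Consequently, for every $t$,
$$\nu_\alpha(W)\le\frac1t\Big\|\sum_{s<t}\Phi^s\big(W\chi(x+\epsilon\hat n)\big)\Big\|_2+O_\chi(|\epsilon|).$$

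Let $\epsilon\to0$ with $t$ fixed. Then $U_{\alpha,x}^{\pm1}\to U_{p/q,x}^{\pm1}$ and $\chi(x+\epsilon\hat n)\to\chi(x)$ strongly. Therefore
$$\limsup_{\alpha\to p/q}\nu_\alpha(W)^2\le\int_0^1\chi(x)^2\Big\|\frac1t\sum_{s<t}U_{p/q,x}^{-s}WU_{p/q,x}^s\delta_0\Big\|^2dx.$$

Now let $t\to\infty$. The integrand is uniformly bounded. By (11) and the reverse Fatou lemma, the left side is at most $C\eta^2\int\chi^2\le C'\eta$. Since $\eta$ is arbitrary, $\nu_\alpha(W)\to0$ as $\alpha\to p/q$ with $\alpha\ne p/q$. ∎

### 5.3. The cosine bands do not cross

**Proposition 11.** Let $q$ be an odd prime, $q\nmid p$, and $V=\kappa\cos\theta$. For all $\kappa$ outside a countable set, $M(\theta)$ has simple spectrum for every real $\theta$.

*Proof.* Completing the square in the Gauss sum gives $\Theta_{jk}=\Theta_{00}\,\omega^{(k-j)^2}$, where $\Theta_{00}\ne0$ and $\omega$ is a primitive $q$-th root of unity. So $\Theta$ is the Fourier matrix $(\omega^{-2jk})$ multiplied on both sides by invertible diagonal matrices.

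Chebotarëv's theorem states that every square minor of a Fourier matrix of prime order is nonzero. As in Tao [7], it follows that
$$\varphi\ne0\ \Longrightarrow\ \varphi\text{ and }\Theta\varphi\text{ together have at most }q-1\text{ zero entries}.\tag{12}$$

Let $u_j=(\cos(2\pi j/q),-\sin(2\pi j/q))$. For $z\in\mathbb C^2$, put
$$\mathcal M(z)=\Theta\operatorname{diag}(e^{-iz\cdot u_j}).$$
Then $M(\theta)=\mathcal M(\kappa\cos\theta,\kappa\sin\theta)$.

Let $\mathcal Z$ be the set of $z$ for which $\mathcal M(z)$ has an eigenspace of dimension at least two. This condition is equivalent to linear dependence of $1,\mathcal M,\dots,\mathcal M^{q-1}$. So $\mathcal Z$ is a closed analytic subset of $\mathbb C^2$.

*Claim: $\operatorname{Im}z$ is bounded on $\mathcal Z$.* Suppose that $z_k\in\mathcal Z$ and $|\operatorname{Im}z_k|\to\infty$. Choose a two-dimensional space $L_k$ of eigenvectors with eigenvalue $\lambda_k\neq0$. For $\psi\in L_k$,
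$$(\Theta^{-1}\psi)_j=\mu_{k,j}\psi_j,\qquad\mu_{k,j}=e^{-iz_k\cdot u_j}/\lambda_k.$$
Pass to a subsequence along which $L_k\to L$ in the Grassmannian, each $\mu_{k,j}\to\mu_j$ in the Riemann sphere, and $\operatorname{Im}z_k/|\operatorname{Im}z_k|\to y$.

Let $I=\{j:\mu_j\ne0,\infty\}$. Since
$$|\mu_{k,j}/\mu_{k,l}|=e^{\operatorname{Im}z_k\cdot(u_j-u_l)},$$
the number $y\cdot u_j$ is constant on $I$. A line meets a circle in at most two points, so $|I|\le2$.

For $\psi\in L$, put $\varphi=\Theta^{-1}\psi$. Passing to the limit gives:

- $\psi_j=0$ if $\mu_j=\infty$;
- $\varphi_j=0$ if $\mu_j=0$;
- $\varphi_j=\mu_j\psi_j$ if $j\in I$.

The first two cases supply $q-|I|$ zero entries. If $I$ is empty, this contradicts (12). Otherwise, since $\dim L=2$, we can choose a nonzero $\psi\in L$ vanishing at one index of $I$. Then $\varphi$ vanishes there too. This gives at least $q-|I|+2\ge q$ zeros, again contradicting (12). The claim follows.

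Let $Y$ be an irreducible component of $\mathcal Z$. By the claim,
$$|e^{-z_1^2-z_2^2}|=e^{|\operatorname{Im}z|^2-|\operatorname{Re}z|^2}$$
tends to zero at infinity on $Y$, so it attains a maximum there. By the maximum principle it is constant on $Y$. Hence $Y$ is compact, and a compact irreducible analytic subset of $\mathbb C^2$ is a point. Thus $\mathcal Z$ is countable.

For real $z$, the matrix $\mathcal M(z)$ is unitary, so its spectrum is simple unless $z\in\mathcal Z$. It therefore suffices to exclude $\kappa\in\{\pm|z|:z\in\mathcal Z\cap\mathbb R^2\}$. ∎

**Proof of part (iii).** Take the union of these exceptional sets over all reduced fractions $p/q$ with $q$ an odd prime. This union is countable. For every other $\kappa$, Proposition 10 shows that $\Omega_V$ contains a punctured neighbourhood of each such fraction. These fractions are dense in $\mathbb R$. ∎

## References

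1. J. Bourgain, *Estimates on Green's functions, localization and the quantum kicked rotor model*, Ann. of Math. 156 (2002).
2. J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Princeton University Press, 2005.
3. G. Casati, B. Chirikov, F. Izrailev, J. Ford, *Stochastic behavior of a quantum pendulum under a periodic perturbation*, Lecture Notes in Physics 93 (1979).
4. G. Casati, I. Guarneri, *Non-recurrent behaviour in quantum dynamics*, Comm. Math. Phys. 95 (1984).
5. S. Fishman, D. Grempel, R. Prange, *Chaos, quantum recurrences, and Anderson localization*, Phys. Rev. Lett. 49 (1982).
6. H. Krüger, *On the spectrum of skew-shift Schrödinger operators*, arXiv:1009.0913.
7. T. Tao, *An uncertainty principle for cyclic groups of prime order*, Math. Res. Lett. 12 (2005).
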